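\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\A}{\mathfrak A}
\newcommand{\M}{\mathfrak M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\par\nopagebreak\smallskip}

\begin{document}

\title{Quasi-static evolution of nonequilibrium\\ steady states at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A two-level system coupled to several reservoirs of free fermions at different temperatures is studied without assuming that the coupling is weak. The slowly driven system is shown to follow its instantaneous nonequilibrium steady state (NESS) whenever the frozen system relaxes. No spectral gap or analyticity is needed, and finite smoothness gives the optimal error $O(\tau^{-1})$. Relaxation is proven for {\it every} nonzero coupling constant if one form factor has no zeros, and for all coupling constants outside a discrete set if the form factors are analytic and satisfy the Fermi golden rule. An example shows that exceptional couplings do occur.
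\end{abstract}

\section{Introduction}

A finite quantum system in contact with reservoirs at different temperatures is expected to settle into a nonequilibrium steady state. For free reservoirs this is a theorem when the coupling constant $g$ is small ([JP1, MMS]; see [DK] for a method that avoids analyticity). Smallness of $g$ is still assumed in the most recent treatments of the spin-fermion model [BBJPP1,2]. The results known to us beyond weak coupling concern quasi-free models [AJPP], models with another small parameter [KMS], or classical systems [JP2, EPR].

Abou Salem [AS] asked how a NESS responds when the interaction is changed over a long time $\tau$. For a two-level system coupled to $n$ fermionic reservoirs, he proved that the true state and the instantaneous NESS differ by $O(\tau^{-1})$ ([AS], Theorem 5.1). He assumed small $g$, the Fermi golden rule, and analytic form factors and observables. His abstract tool has since been extended [Jo, AFGG, Sch], but these extensions take as input a smooth family of spectral projections, which for this model has been available only at small $g$. At equal temperatures more is known: return to equilibrium of the frozen systems already implies the adiabatic theorem ([ASF, JP3]; see also [JPT]). That argument represents all instantaneous states by vectors in one Hilbert space, and does not apply to steady states that fail to be normal.

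Here we remove the restriction to weak coupling. For the model of [AS], with form factors in a Sobolev space $H^p$, $p>1$, we prove the following.
\begin{itemize}
\item Relaxation of the frozen system implies the adiabatic theorem, for all observables and all normal initial states. For $p>3$, Lipschitz driving and sufficiently regular observables, the error starting from a NESS or a product state is $O(\tau^{-1})$.
\item If one form factor has no zeros, the frozen system relaxes for every $g\neq0$.
\item Under the hypotheses of [AS] on the form factors, it relaxes for all $g$ outside a discrete set. This set may contain nonzero points, so the statement ``for all $g\ne0$'' is false under those hypotheses.
\end{itemize}
To our knowledge, the last two statements are new for the general model even when the interaction is constant in time.

Several classical ideas enter the proofs. We use the glued representation of [JP1], in which the reservoirs move by translation, as in Lax--Phillips theory. Loss of memory is measured by a version of Dobrushin's contraction coefficient. The all-coupling theorem combines a reduction formula of the type in [LSZ] with Wiener's Tauberian theorem; nonvanishing spectral densities and controllability play similar roles in [JP2, EPR]. For analytic form factors we combine complex translations [JP1] with an argument of HVZ type.

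The paper is arranged as follows. Section 2 contains a general adiabatic theorem (Theorem 2.3), and section 3 describes the model. In section 4 we determine when the frozen system relaxes (Theorems 4.2 and 4.3). The main result, Theorem 5.1, is in section 5. The remaining proofs are in the Appendix.

\section{A general adiabatic theorem}

Let $\h=L^2(\R,dx;\cB)$, with $\cB$ a separable Hilbert space, and let
$$\cH=\C^d\otimes\cF(\h)^{\otimes n},$$
where $\cF$ denotes fermionic Fock space. The operators $a_i(h)$, $a_i^*(h)$ and $P_i=(-1)^{N_i}$ act on the $i$th Fock factor, so operators with different indices commute. We put $\varphi_i(h)=a_i(h)+a_i^*(h)$. Let $\A$ be the $C^*$-algebra generated by the matrices $M_d$ and all $a_i(h)$. With $h_t(x)=h(x-t)$, let $L_0$ be the second quantized generator of translations, so that $e^{-itL_0}a_i(h)e^{itL_0}=a_i(h_t)$. Free particles thus move to the right.

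A closed subspace $\kk\subset\h$ gives a factorization $\cH=\cH_\kk\otimes\cF(\kk^\perp)^{\otimes n}$ in which $M_d$ and the $a_i(h)$, $h\in\kk$, generate the von Neumann algebra $\M_\kk=B(\cH_\kk)\otimes1$. Let $E_\kk:B(\cH)\to\M_\kk$ be the partial expectation in the vacuum of the second factor, and let $\Pi_\kk$ project onto the vectors with no particles in $\kk^\perp$. Then $\Pi_\kk$ commutes with $\M_\kk$, and
$$\Pi_\kk A\Pi_\kk=E_\kk(A)\Pi_\kk .$$
On a Wick monomial, $E_\kk$ projects each test function onto $\kk$. Hence $E_\kk E_{\kk'}=E_{\kk\cap\kk'}$ if the two orthogonal projections commute, and $E_\kk A\to A$ for $A\in\A$ as $\kk\uparrow\h$. We identify an interval $I$ with $L^2(I;\cB)$, and abbreviate
$$\M_r=\M_{(-\infty,r]},\qquad \Pi_r=\Pi_{[-r,\infty)} .$$

Consider the operators $L(s)=L_0+W(s)$, under the following assumptions.
\begin{itemize}
\item[(A1)] The map $[0,1]\ni s\mapsto W(s)=W(s)^*\in\A$ is norm continuous. We set $W(s)=W(0)$ for $s<0$.
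\item[(A2)] There is a nonincreasing integrable function $\epsilon$ on $[0,\infty)$ such that $\dist(W(s),\M_{[-r,r]})\le\epsilon(r)/2$ for all $s$ and $r$.
\end{itemize}
Thus $\|W(s)-E_\kk W(s)\|\le\epsilon(r)$ whenever $\kk\supset[-r,r]$. Put $\eta(r)=\int_r^\infty\epsilon$.

\head{Lemma 2.1}
{\it Let $U$ be the propagator of $L(s(\cdot))$ over a time interval of length $t$, where $s(\cdot)$ is any continuous function, and let $b,r\ge0$.
\begin{itemize}
\item[(i)] If $t\ge b-r$, $A\in\M_b$ and $0\le A\le1$, there is $A'\in\M_r$ with $0\le A'\le1$ and $\|U^*AU-A'\|\le\eta(r)$.
\item[(ii)] If $t\ge b-r$, there is a unitary $U'$ with $\|U-U'\|\le\eta(r)$ that maps $\Ran\Pi_b$ into $\Ran\Pi_r$.
\item[(iii)] For each $\delta>0$ there is a finite-dimensional $\kk\subset(-\infty,r]$, independent of $U$ and $b$, such that
$$|\langle U\Psi,(A-E_\kk A)U\Psi\rangle|\le\delta\|A\|$$
for all $A\in\M_r$, all unit vectors $\Psi\in\Ran\Pi_b$, and $t\ge b+r$.
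\end{itemize}}

\noindent{\it Proof.} By Duhamel's formula, two unitary propagators differ by at most the time integral of the norm of the difference of their generators. Also, for unitaries $U,U'$ and $0\le A\le1$, subtracting $1/2$ from $A$ shows that
\begin{equation}\label{half}
\|U^*AU-U'^*AU'\|\le\|U-U'\| .
\end{equation}

(i) Write $U=e^{-itL_0}\Gamma$. The generator of $\Gamma$ at time $v$ is some $W(s)$ translated to the left by $v$. Applying $E_{(-\infty,r]}$ changes it by at most $\epsilon(r+v)$. This gives a unitary $\Gamma'\in\M_r$ with $\|\Gamma-\Gamma'\|\le\eta(r)$. Take $A'=\Gamma'^*e^{itL_0}Ae^{-itL_0}\Gamma'$.

(ii) Write instead $U=\Gamma e^{-itL_0}$. The generator of $\Gamma$ at time $t-v$ is now translated to the right by $v$. Applying $E_{[-r,\infty)}$ gives a unitary $\Gamma'$ that commutes with $\Pi_r$ and is within $\eta(r)$ of $\Gamma$. Take $U'=\Gamma'e^{-itL_0}$.

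(iii) Proceed as in (ii), but apply $E_{\kk'}$ with $\kk'=\kk\oplus[r,\infty)$. The change of the generator is bounded, and is at most $\epsilon(v-r)$ for $v\ge r$. For fixed $v$ it tends to zero as $\kk\uparrow(-\infty,r]$, uniformly in $s$ by compactness. By dominated convergence, we can choose $\kk$ so that $U\Psi$ is always within $\delta/4$ of a unit vector in $\Ran\Pi_{\kk'}$. In that vector, $A$ and $E_{\kk'}A=E_\kk A$ have the same expectation. $\Box$

\bigskip
Let $\alpha_s^t(A)=e^{itL(s)}Ae^{-itL(s)}$ be the frozen dynamics. We call $W(s)$ {\it relaxing} if there is a state $\nu_s$ on $\A$ such that
$$\lim_{t\to\infty}\rho(\alpha_s^t(A))=\nu_s(A)$$
for all density matrices $\rho$ and all $A\in\A$. For self-adjoint $B$, let $\osc_rB$ be the diameter of the set of expectations of $B$ in unit vectors of $\Ran\Pi_r$. Define
$$\kappa_s(r,t)=\sup\{\osc_r\alpha_s^t(A):A\in\M_r,\ 0\le A\le1\}.$$
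This number lies in $[0,1]$, is nondecreasing in $r$, and is continuous in $s$. We drop the index $s$ when it is fixed.

\head{Lemma 2.2 (Zero-one law)}
{\it The following are equivalent.
\begin{itemize}
\item[(a)] $W$ is relaxing.
\item[(b)] $\kappa(r,t)+4\eta(r)<1$ for some $r,t\ge0$.
\item[(c)] $\lim_{t\to\infty}\kappa(r,t)=0$ for every $r$.
\end{itemize}}

\noindent{\it Proof.} We first establish two inequalities:
\begin{align}
\kappa(R,t)&\le\kappa(r,t_0)+4\eta(r)\qquad(R\ge r,\ t\ge t_0+2(R-r)),\label{scale}\\
\kappa(r,2t)&\le\kappa(r,t)^2+8\eta(r).\label{square}
\end{align}
For (\ref{scale}), split $t=t_1+t_0+t_2$ with $t_1,t_2\ge R-r$. Apply Lemma 2.1(ii) to the first time interval and Lemma 2.1(i) to the last. Each replacement changes the oscillation by at most $2\eta(r)$.

For (\ref{square}), approximate $\alpha^t(A)$ by $A'\in\M_r$ as in Lemma 2.1(i), and put $A''=E_{[-r,\infty)}A'\in\M_r$. The spectrum of $A''$ has diameter $\osc_rA'\le\kappa(r,t)+2\eta(r)$. The operators $A'$ and $A''$ have the same expectations on $\Ran\Pi_r$, so Lemma 2.1(ii) gives
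\begin{equation}\label{reset}
\osc_r\alpha^t(A')\le\osc_r\alpha^t(A'')+4\eta(r).
\end{equation}
Hence $\osc_r\alpha^{2t}(A)\le\kappa(r,t)(\kappa(r,t)+2\eta(r))+6\eta(r)$, which implies (\ref{square}).

Let $\kappa_\infty=\lim_r\limsup_t\kappa(r,t)$. By (\ref{square}), $\kappa_\infty\le\kappa_\infty^2$, so $\kappa_\infty$ is $0$ or $1$. By (\ref{scale}), (b) implies $\kappa_\infty<1$, and hence (c). Clearly (c) implies (b).

Assume (c). Let $\rho(\Pi_r)=1$ and $A\in\M_r$, $0\le A\le1$. By Lemma 2.1(ii),
\begin{equation}\label{cauchy}
|\rho(\alpha^{t+t'}(A))-\rho(\alpha^t(A))|\le\kappa(r,t)+\eta(r)\qquad(t'\ge0).
\end{equation}
Since $r$ may be increased at will, $\rho(\alpha^t(A))$ converges, and by (c) the limit does not depend on $\rho$. Density gives (a).

Assume (a), and fix $b$ and $\delta>0$. Let $\Psi\in\Ran\Pi_b$ be a unit vector and $A\in\M_b$, $0\le A\le1$. By Lemma 2.1(iii), replacing $A$ by $B=E_\kk A$, which lies in a fixed finite-dimensional subalgebra of $\M_b\cap\A$, changes $\langle\Psi,\alpha^t(A)\Psi\rangle$ by at most $\delta$ for $t\ge2b$. Choose $r\ge b$ with $\eta(r)\le\delta$, let $\kk'$ be the subspace given by Lemma 2.1(iii) for this $r$, and put $\Phi=e^{-i(b+r)L}\Psi$. Parts (i) and (iii) of that lemma give
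$$|\langle\Phi,(\alpha^t(B)-E_{\kk'}\alpha^t(B))\Phi\rangle|\le3\delta .$$
By (a) and finite dimensionality, $E_{\kk'}\alpha^t(B)\to\nu(B)1$ in norm, uniformly in $B$. Hence $\limsup_t\kappa(b,t)\le8\delta$, which proves (c). $\Box$

\bigskip
To obtain a rate, we introduce
$$\|A\|_p=\|A\|+\sup_{r\ge0}(1+r)^p\dist(A,\M_{[-r,r]})$$
and one more assumption.
\begin{itemize}
\item[(A3)] For some $p>1$, the map $s\mapsto W(s)$ is bounded and Lipschitz in the norm $\|\cdot\|_p$.
\end{itemize}
Let $S$ be the set of $s\in[0,1]$ for which $W(s)$ is relaxing. Let $\rho^{(t)}$ be the state at time $t$ under the evolution generated by $L(t/\tau)$. For $\tau\ge2$, put
$$e_p(\tau)=\begin{cases}\tau^{-1},&p>3,\\ \tau^{-1}\log\tau,&p=3,\\ \tau^{-(p-1)/2},&1<p<3.\end{cases}$$

\head{Theorem 2.3 (A general adiabatic theorem)}
{\it Assume (A1) and (A2). Then $S$ is open in $[0,1]$, and the following holds for every compact $K\subset S\cap(0,1]$.
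\begin{itemize}
\item[(i)] For every density matrix $\rho^{(0)}$ and every $A\in\A$,
$$\lim_{\tau\to\infty}\sup_{s\in K}|\rho^{(\tau s)}(A)-\nu_s(A)|=0 .$$
\item[(ii)] If (A3) holds and $\rho^{(0)}(\Pi_0)=1$, this supremum is at most $C\|A\|_p\,e_p(\tau)$, with $C$ independent of $A$ and $\tau$.
\item[(iii)] If $0\in S$ and $\rho^{(0)}=\nu_0$, the conclusions of (i) and (ii) hold for every compact $K\subset S$.
\end{itemize}}

\noindent{\it Proof.} Condition (b) of Lemma 2.2 is open in $s$. Moreover, $\kappa_s(r,t)\to0$ uniformly on compact subsets of $S$. Indeed, given $\delta$, increase $r$ until $4\eta(r)\le\delta$. An inequality $\kappa_s(r,t_0)<\delta$ persists near $s$, and there (\ref{scale}) gives $\kappa(r,t)\le2\delta$ for all $t\ge t_0$. Now take a finite cover.

Put $\Delta_v=W(s-v/\tau)-W(s)$. For $T\le\tau s$, Duhamel's formula reads
\begin{equation}\label{duhamel}
\rho^{(\tau s)}(A)-\rho^{(\tau s-T)}(\alpha_s^T(A))
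=i\int_0^T\rho^{(\tau s-v)}\big([\Delta_v,\alpha_s^v(A)]\big)\,dv .
\end{equation}
If $\rho^{(0)}(\Pi_r)=1$ and $A\in\A\cap\M_r$, $0\le A\le1$, then Lemma 2.1(ii) and (\ref{cauchy}) give
\begin{equation}\label{boundary}
|\rho^{(\tau s-T)}(\alpha_s^T(A))-\nu_s(A)|\le\kappa_s(r,T)+2\eta(r).
\end{equation}

(i) Let $\tau\to\infty$, then $T\to\infty$, then $r\to\infty$ in (\ref{duhamel}) and (\ref{boundary}). General $\rho^{(0)}$ and $A$ follow by density.

(ii) We may take $\eta(r)=c(1+r)^{1-p}$. For $m\ge4$ put $k(r)=\kappa_s(r,mr)$. By (\ref{scale}) and (\ref{square}),
$$k(3r)\le\kappa_s(r,2mr)+4\eta(r)\le k(r)^2+12\eta(r).$$
Let $B=13\cdot3^{p-1}$. Choose $r_0\ge1$ with $B^2\eta(r_0)\le1$. Then choose $m$ so large that $k(r)\le B\eta(r)$ for $r\in[r_0,3r_0]$ and $s\in K$. This bound passes from $r\ge r_0$ to $3r$, because $k(3r)\le13\eta(r)\le B\eta(3r)$. Therefore
\begin{equation}\label{decay}
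\kappa_s(t/m,t)\le C(1+t)^{1-p}\qquad(t\ge0,\ s\in K).
\end{equation}

We may assume $A=A^*$. In the integrand of (\ref{duhamel}), put $r=v/m$. Replace $A$ and $\Delta_v$ by their images $A'$ and $\Delta'$ under $E_{[-r,r]}$. Using Lemma 2.1(ii), replace $\rho^{(\tau s-v)}$ by a state $\rho'$ with $\rho'(\Pi_r)=1$. Since $\|\Delta_v\|_p\le Cv/\tau$, the total error is at most $C\|A\|_p(v/\tau)(1+v)^{1-p}$. As $\Delta'$ commutes with $\Pi_r$,
$$|\rho'([\Delta',\alpha_s^v(A')])|\le\|\Delta'\|\,\osc_r\alpha_s^v(A'),$$
and by (\ref{decay}) this obeys the same bound. Using (\ref{boundary}) with $r=T/m$, we obtain
$$|\rho^{(\tau s)}(A)-\nu_s(A)|\le C\|A\|_p\Big(T^{1-p}+\frac1\tau\int_0^T(1+v)^{2-p}dv\Big).$$
Take $T=\sqrt\tau$, which is allowed for large $\tau$.

(iii) Start at a time $t_0<0$ from a state with $\rho(\Pi_0)=1$. The estimates above now hold for $T\le\tau s-t_0$, with constants independent of $t_0$. As $t_0\to-\infty$, the state at time $0$ converges to $\nu_0$ on $\A$. $\Box$

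\bigskip
For constant $W$, conclusion (i) is the definition of relaxation. The restriction to $S$ therefore cannot be dropped.

\section{The model}

We use the model of [AS], section 3.

\head{The small system}
The small system $\Sigma$ has the algebra $M_2$ and the Hamiltonian $H^\Sigma=\omega_0\sigma_3$, with $\omega_0>0$.

\head{The reservoirs}
Reservoir $i$ is a free Fermi gas at inverse temperature $0<\beta_i<\infty$. Its one-particle space is $L^2(\R^+,m(u)du;\cB)$, its one-particle energy is $u$, and its annihilation operators are $b_i(f)$. Fix a complex conjugation on $\cB$, and put
$$\tilde f(u)=\sqrt{m(u)}f(u)\quad(u\ge0),\qquad\tilde f(-u)=\overline{\tilde f(u)},$$
$$f_\beta(u)=(1+e^{-\beta u})^{-1/2}\tilde f(u),\qquad
F(x)=(2\pi)^{-1/2}\int_\R e^{iux}f_\beta(u)\,du .$$
In the glued Araki--Wyss representation [ArWy, JP1], followed by this Fourier transform, the reservoir is realized on $\cF(\h)$. The vacuum represents its equilibrium state, $L_0$ implements its dynamics, and $b_i(f)+b_i^*(f)$ becomes $\varphi_i(F)$, with $\beta=\beta_i$.

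\head{The coupled system}
The observable algebra $\cO$ is the tensor product of $M_2$ and the $n$ reservoir algebras. It is thus a $C^*$-subalgebra of $\A$, with $d=2$. The {\it normal} states of $\cO$ are those given by density matrices on $\cH$. The interaction is $g\sum_i\sigma_1\otimes[b_i(f_i(s))+b_i^*(f_i(s))]$ with $g\in\R$, so that
$$W(s)=\omega_0\sigma_3+g\sum_{i=1}^n\sigma_1\varphi_i(F_i(s)).$$
We always assume (B1) below, and use (B2) only for rates.
\begin{itemize}
\item[(B1)] For some $p>1$, each $s\mapsto\tilde f_i(\cdot,s)$ is continuous into the Sobolev space $H^p(\R;\cB)$.
\item[(B2)] These maps are Lipschitz into $H^p(\R;\cB)$.
\end{itemize}
The factor $(1+e^{-\beta u})^{-1/2}$ is bounded together with all its derivatives, so $\|(1+|x|)^pF\|\le C\|\tilde f\|_{H^p}$. Hence (B1) implies (A1) and (A2), with $\epsilon(r)=C|g|(1+r)^{-p}$, and also $F_i\in L^1(\R;\cB)$. Likewise (B2) implies (A3).

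At a fixed $s$ we shall consider three conditions.
\begin{itemize}
\item[(NZ)] {\it No zeros.} For at least one $i$, $\tilde f_i(u)\ne0$ for all $u\in\R$.
\item[(FGR)] {\it Fermi golden rule.} $\sum_i\|\tilde f_i(2\omega_0)\|_\cB^2>0$.
\item[(AN)] {\it Analyticity.} For some $\mu>0$ and all $i$, $e^{\mu|x|}F_i\in\h$.
\end{itemize}

In [AS] it is assumed that $e^{-\beta_iu/2}\tilde f_i$ and its first two $s$-derivatives lie in the Hardy class of a strip. By symmetry the same holds for $e^{\beta_iu/2}\tilde f_i$, and hence for $\tilde f_i$ and $f_{i,\beta_i}$ on a smaller strip. With bounds uniform in $s$, as used there, the Paley--Wiener theorem then gives (AN), and (B1), (B2) for every $p$.

\section{NESS at arbitrary coupling}

In this section $s$ is fixed. We call $g$ {\it regular} if there is a state $\nu$ on $\cO$, the NESS, such that $\rho(\alpha^t(A))\to\nu(A)$ as $t\to\infty$ for every normal $\rho$ and every $A\in\cO$. Otherwise $g$ is {\it exceptional}.

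\head{Lemma 4.1}
{\it The coupling $g$ is regular if and only if $W$ is relaxing.}

\head{Theorem 4.2 (NESS)}
{\it \begin{itemize}
\item[(i)] Under (NZ), every $g\ne0$ is regular.
\item[(ii)] Under (FGR), there is $g_1>0$ such that every $0<|g|<g_1$ is regular. If (FGR) holds for all $s\in[0,1]$, then $g_1$ can be chosen independent of $s$.
\item[(iii)] Under (FGR) and (AN), every bounded interval contains only finitely many exceptional couplings.
\end{itemize}}

Part (i) has a counterpart for arbitrary finite systems.

\head{Theorem 4.3}
{\it Let $W=H^\Sigma+g\sum_iQ_i\varphi_i(F_i)$, with self-adjoint $H^\Sigma,Q_i\in M_d$ and $\tilde f_i\in H^p$, $p>1$. Suppose that no $\tilde f_i$ has a zero, and that the matrices $(\ad H^\Sigma)^mQ_i$, $m\ge0$, $1\le i\le n$, generate $M_d$. Then $W$ is relaxing for every $g\neq0$.}

\bigskip
In Theorem 4.2(iii) the exceptional set cannot be replaced by $\{0\}$.

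\head{Proposition 4.4}
{\it Let $n=2$, $\cB=\C$, $\omega_0=1$ and $\tilde f_1=\tilde f_2=(u^2-1)e^{-u^2}$. Then (FGR) and (AN) hold, but $g^2=2\sqrt{2/\pi}$ is exceptional for all $\beta_1,\beta_2$.}

\bigskip
We prove Theorems 4.2(i) and 4.3 here, and the other statements in the Appendix. If relaxation fails, the zero-one law gives two states that remain distinguishable for arbitrarily long times. We show that acting with outgoing fields preserves this distinction, and that the same fields can be used to steer both states to a common one.

\bigskip
\noindent{\it Proof of Theorems 4.2(i) and 4.3.} Absorb $g$ into the $F_i$, and write $W=H^\Sigma+V$, with $V=\sum_iV_i$ and $V_i=Q_i\varphi_i(F_i)$. Let $I$ be the set of $i$ for which $\tilde f_i$ has no zero. In the two-level case $Q_i=\sigma_1$, and we may assume $1\in I$.

\medskip
{\it Step 1: asymptotic fields.} Let $h\in\h$ have compact support, and put
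$$c_i(h)=P_ia_i(h),\quad\gamma_i=Q_iP_i,\quad
c_i(h;t)=\alpha^t(c_i(h_t)),\quad\gamma_i(t)=\alpha^t(\gamma_i).$$
The operator $c_i(h)$ anticommutes with $\gamma_i$ and commutes with $\gamma_j$ for $j\ne i$. It also commutes with $\M_\kk$ if $h\perp\kk$. Since $\gamma_i$ commutes with $L_0$, $\gamma_i(t)$ is norm continuous. The anticommutation relations give $[W,c_i(h)]=-\langle h,F_i\rangle\gamma_i$, and therefore
\begin{equation}\label{eom}
c_i(h;t)-c_i(h;t')=-i\int_{t'}^t\langle h_v,F_i\rangle\,\gamma_i(v)\,dv .
\end{equation}
The function $v\mapsto\langle h_v,F_i\rangle$ is integrable. Hence the norm limits $c_i^{\rm in}(h)=c_i(h;-\infty)$ and $c_i^{\rm out}(h)=c_i(h;+\infty)$ exist.

An {\it ordered product} is an operator
$$Z=\gamma_{j_1}(t_1)\cdots\gamma_{j_m}(t_m),\qquad t_1\ge\dots\ge t_m,\quad j_l\in I,\quad m\ge0 .$$
Let $Z_i(v)$ be obtained from $Z$ by inserting $\gamma_i(v)$ at its chronological place, and multiplying by $-1$ for each factor $\gamma_i$ to its left. Move $c_i(h;\cdot)$ through $Z$ from left to right, using (\ref{eom}) between consecutive times. For $-\infty\le t\le t_m$ this gives
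\begin{equation}\label{lsz}
c_i^{\rm out}(h)Z=\pm Zc_i(h;t)-i\int_t^\infty\langle h_v,F_i\rangle\,Z_i(v)\,dv .
\end{equation}
The same formula holds for the adjoint fields, with the complex conjugate kernel.

\medskip
{\it Step 2: two distinguishable states.} Suppose that $W$ is not relaxing. By Lemma 2.2, $\kappa(k,4k)\to1$. So there are unit vectors $\Phi_k,\Phi_k'\in\Ran\Pi_k$ and operators $A_k\in\M_k$, $0\le A_k\le1$, such that
$$X_k=\alpha^{2k}(A_k),\qquad\Psi_k=e^{-2ikL}\Phi_k,\qquad\Psi_k'=e^{-2ikL}\Phi_k'$$
satisfy $(1-X_k)\Psi_k\to0$ and $X_k\Psi_k'\to0$.

For large $k$, $h_{-2k}$ is supported in $x<-k$ and $h_{2k}$ in $x>k$. Then $c_i(h;-2k)\Psi_k=0$, and $c_i(h;2k)$ commutes with $X_k$. Consequently
$$\|c_i^{\rm in}(h)\Psi_k\|\to0,\qquad\|[X_k,c_i^{\rm out}(h)]\|\to0 .$$
Define the norm closed subspace
$$\cJ=\{B\in B(\cH):\|(1-X_k)B\Psi_k\|\to0\}.$$
It contains $1$ and every operator $Bc_i^{\rm in}(h)$. It is invariant under left multiplication by the outgoing fields and their adjoints.

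\medskip
{\it Step 3: all ordered products lie in $\cJ$.} We use induction on $m$. Let $Z\in\cJ$ be an ordered product, $i\in I$, and $\ell$ a bounded functional that vanishes on $\cJ$. By (\ref{lsz}) with $t=-\infty$,
$$\int_\R\langle h_v,F_i\rangle\,\ell(Z_i(v))\,dv=0$$
for all $h$ of compact support. The kernels $v\mapsto\langle h_v,F_i\rangle$ form a translation invariant subspace of $L^1(\R)$. Their Fourier transforms are multiples of $\langle\hat h(u),f_{i,\beta_i}(u)\rangle_\cB$, and have no common zero because $i\in I$. By Wiener's theorem, a subspace with these two properties is dense in $L^1(\R)$ ([Ru], Theorem 9.4). Hence $\ell(Z_i(v))=0$ almost everywhere. By continuity and the Hahn--Banach theorem, $\gamma_i(v)Z\in\cJ$ for all $v\ge t_1$.

\medskip
{\it Step 4: an algebra of admissible operations.} Let $\cJ_t$ be the set of $B$ such that $ZB\in\cJ$ for every ordered product $Z$ whose times are all at least $t$. These are closed subspaces that increase with $t$, and $1\in\cJ_t\subset\cJ$ by Step 3. By norm continuity of the ordered products, $\cJ_t=\bigcap_{t'>t}\cJ_{t'}$. Put
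$$\cG=\{G\in B(\cH):\alpha^t(G)\cJ_t\subset\cJ_t\ \text{for all }t\}.$$
This is a norm closed unital algebra. For $i\in I$ it contains $\gamma_i$ by definition, and it contains $c_i(h)$ and $c_i(h)^*$ by (\ref{lsz}). Hence it contains
$$V_i=\gamma_i\,(c_i(F_i)-c_i(F_i)^*),\qquad i\in I .$$
If $G\in\cG$ commutes with $L_0$, then $[W,G]\in\cG$. To see this, let $B\in\cJ_t$. The right difference quotients of $\alpha^t(G)B$ converge in norm to $i\alpha^t([W,G])B$, and they eventually lie in $\cJ_{t'}$ for any given $t'>t$.

We claim that $V\in\cG$. In Theorem 4.3 this is clear, since $I$ contains all indices. In the two-level case, $V_j$ commutes with $\gamma_1$ for $j\ne1$, so
$$2i\omega_0\sigma_2P_1=[W,\gamma_1]-[V_1,\gamma_1]\in\cG .$$
Thus $\sigma_3=-i\gamma_1\sigma_2P_1\in\cG$, and $V=\frac12[W,\sigma_3]\sigma_3\in\cG$.

Since $H^\Sigma=W-V$, induction on $m$ shows that $\cG$ contains the unital algebra $\cG_0$ generated by the operators $((\ad H^\Sigma)^mQ_i)P_i$, $i\in I$. On each joint eigenspace of $P_1,\dots,P_n$, this algebra acts as all of $M_d$. For each such eigenspace and each matrix unit, choose an element of $\cG_0$ that acts there as that matrix unit. The resulting finite family $(G_l)$ satisfies
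\begin{equation}\label{units}
\sum_lG_l^*yG_l\ge(\operatorname{tr}y)1\ge\|y\|1\qquad(0\le y\in M_d).
\end{equation}

\medskip
{\it Step 5: the contradiction.} The unitary $\Gamma_t=e^{itL}e^{-it(L_0+H^\Sigma)}$ solves $\dot\Gamma_t=i\alpha^t(V)\Gamma_t$. Its Dyson series and Step 4 give $\Gamma_t\in\cJ_t$ for $t\ge0$, and so $\alpha^t(G_l)\Gamma_t\in\cJ$. Fix $r>0$ and take $t=2r$. The last statement means that
$$\|(1-Y_k)G_l\,\Xi_k\|\to0,\qquad
Y_k=\alpha^{2k-2r}(A_k),\quad\Xi_k=e^{-2ir(L_0+H^\Sigma)}\Psi_k .$$
Let $k\ge r$. By Lemma 2.1(ii), $\Xi_k$ is within $\eta(r)$ of a unit vector with no particles in $(-\infty,r]$. The operators $G_l$ preserve this property. By Lemma 2.1(i), $Y_k$ is within $\eta(r)$ of some $Y_k'\in\M_r$ with $0\le Y_k'\le1$. On vectors with no particles in $(-\infty,r]$, $Y_k'$ has the same expectations as the matrix $y_k=E_{[r,\infty)}Y_k'\in M_d$. Summing over $l$ and using (\ref{units}), we find
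$$\limsup_k\|1-y_k\|\le3\eta(r)\sum_l\|G_l\|^2 .$$
The argument applies equally to $(\Psi_k',1-X_k)$ in place of $(\Psi_k,X_k)$, and gives the same bound for $\limsup_k\|y_k\|$. The family $(G_l)$ does not depend on $r$, so these bounds are incompatible for large $r$. $\Box$

\section{Quasi-static evolution of NESS}

We return to the driven model of section 3. Let $S_g$ be the set of $s\in[0,1]$ at which $g$ is regular. For $s\in S_g$, let $\nu_s$ be the instantaneous NESS. Let $\cO^p$ be the dense subalgebra of $\cO$ formed by the polynomials in $M_2$ and the fields $b_i(f)+b_i^*(f)$ with $\tilde f\in H^p$.

\head{Theorem 5.1 (Adiabatic theorem for NESS at arbitrary coupling)}
{\it Assume (B1). Then $S_g$ is open in $[0,1]$. Let $K\subset S_g$ be compact. Suppose either that the initial state is normal and $0\notin K$, or that $0\in S_g$ and the initial state is $\nu_0$.
\begin{itemize}
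\item[(i)] For every $A\in\cO$,
$$\lim_{\tau\to\infty}\sup_{s\in K}|\rho^{(\tau s)}(A)-\nu_s(A)|=0 .$$
\item[(ii)] Assume also (B2). Let the initial state be $\nu_0$, or the product of any state of $\Sigma$ with the equilibrium states of the reservoirs. For $A\in\cO^p$, the supremum in (i) is $O(e_p(\tau))$. In particular, it is $O(\tau^{-1})$ if $p>3$.
\item[(iii)] The set $S_g$ has the following properties.
\begin{itemize}
\item[(a)] If (NZ) holds for every $s$, then $S_g=[0,1]$ for every $g\ne0$.
\item[(b)] If (FGR) holds for every $s$, then $S_g=[0,1]$ for all sufficiently small $g\ne0$.
\item[(c)] If (FGR) and (AN) hold at $s$, then $s\in S_g$ for all $g$ outside a locally finite set. If they hold for almost every $s$, then $S_g$ has full measure for all but countably many $g$.
\end{itemize}
\end{itemize}}

\noindent{\it Proof.} By Lemma 4.1, $S_g$ is the set $S$ of section 2. Elements of $\cO^p$ have finite norm $\|\cdot\|_p$, and the product states in (ii) satisfy $\rho(\Pi_0)=1$. So (i) and (ii) follow from Theorem 2.3.

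Part (iii) is Theorem 4.2, apart from its last sentence. Suppose that for some $\delta>0$ there were infinitely many distinct couplings $g_k$ in a bounded interval with $|[0,1]\setminus S_{g_k}|\ge\delta$. Then the points $s$ lying outside infinitely many $S_{g_k}$ would form a set of measure at least $\delta$. This contradicts Theorem 4.2(iii). Taking a countable union over $\delta$ and over intervals completes the proof. $\Box$

\bigskip
\noindent{\it Remarks.}
\begin{itemize}
\item[(1)] {\it Relation to {\rm[AS]}.} The estimate of [AS], whose proof uses a gap uniform in $s$, corresponds to (ii) together with (iii)(b). Even in that regime, analyticity is now replaced by $H^p$ regularity, and two derivatives in $s$ by a Lipschitz condition. By Theorems 2.3 and 4.3, the conclusion at all $g\ne0$ also holds for $d$-level systems, with $H^\Sigma$ and the $Q_i$ allowed to depend on $s$.

\item[(2)] {\it The rate $\tau^{-1}$ is optimal.} Let $F_i(s)=\lambda_i(s)F_i$, suppose that $S_g=[0,1]$, and start from $\nu_0$. Put $J(s)=i[W(s),\sigma_3]=2g\sum_i\lambda_i(s)\sigma_2\varphi_i(F_i)$. Stationarity gives $\nu_s(J(s))=0$, so
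$$\tau\int_0^1(\rho^{(\tau s)}-\nu_s)(J(s))\,ds=\rho^{(\tau)}(\sigma_3)-\nu_0(\sigma_3)\longrightarrow\nu_1(\sigma_3)-\nu_0(\sigma_3).$$
If this limit is nonzero, the error is not $o(\tau^{-1})$ for at least one of the observables $\sigma_2\varphi_i(F_i)$. For an example, let $\beta_1\ne\beta_2$, and couple only reservoir 1 at $s=0$ and only reservoir 2 at $s=1$. The perturbed KMS states are normal and invariant ([BR], section 5.4), so they determine $\nu_0$ and $\nu_1$. The limit then tends to $\tanh\beta_1\omega_0-\tanh\beta_2\omega_0$ as $g\to0$.

\item[(3)] {\it Equal temperatures.} In this case $\nu_s$ is the perturbed KMS state, for the same reason. Theorems 4.2 and 4.3 then give return to equilibrium beyond weak coupling, which is the hypothesis of the isothermal theorem [ASF, JP3].

\item[(4)] {\it What is not proven.} The constants are not explicit and depend on $g$. We do not claim that the thresholds $p>1$ and $p>3$ are optimal, and we do not locate the exceptional couplings in general. The proofs use boundedness of the fields and do not cover bosonic reservoirs.
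\end{itemize}

\section{Appendix}

\head{Proof of Lemma 4.1}
A relaxing $W$ clearly gives a regular $g$. For the converse, consider the closed left ideal
$$\mathcal L=\{A\in\A:\|Ae^{-itL}\Psi\|\to0\ \text{as }t\to\infty,\ \text{for all }\Psi\}.$$
It suffices to show that $\mathcal Y=\overline{\cO+\mathcal L}$ equals $\A$.

By the Dyson series, $P_i\gamma_i(v)=e^{ivP_iLP_i}\sigma_1e^{-ivL}$ belongs to $\cO$. So (\ref{eom}) gives $P_ic_i^{\rm in}(h)=a_i(h)-B_h$ with $B_h\in\cO$, for $h$ of compact support. As $t\to\infty$,
$$\|c_i^{\rm in}(h)e^{-itL}\Psi\|=\|a_i(h_{-t})\Psi\|+o(1)\to0 .$$
Hence $a_i(h)-B_h\in\mathcal L$. If $B\in\cO$ is a polynomial in $M_2$ and the fields, the anticommutation relations give $a_i(h)B=B'a_i(h)+B''$ with $B',B''\in\cO$. Thus $\mathcal Y$ contains $1$ and is invariant under left multiplication by $\cO$ and by all $a_i(h)$.

If $F$ comes from a test function $f$ as in section 3, then $a_i^*(F)=\varphi_i(F)-a_i(F)$ with $\varphi_i(F)\in\cO$. The complex span of these $F$ is dense in $\h$, because every function in $L^2(\R;\cB)$ has the form $\tilde f+i\tilde f'$ and $(1+e^{-\beta u})^{-1/2}>0$. So $\mathcal Y$ is also invariant under all $a_i^*(h)$, and $\mathcal Y=\A$. $\Box$

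\head{Weak coupling: proof of Theorem 4.2(ii)}
We combine Lemma 2.2 with the second order computation of Davies [Da]. For $A\in M_2$, let $\Lambda_t(A)\in M_2$ be the vacuum expectation of $\alpha^t(A)$. Let $\|\Lambda_t\|$ be the norm of the induced map on self-adjoint matrices modulo scalars, identified with Euclidean $\R^3$ through the Pauli matrices. By (\ref{reset}) with $r=0$, followed by Lemma 2.1(i),
$$\kappa(0,t)\le\|\Lambda_t\|+8\eta(0),\qquad\eta(0)=O(|g|).$$

Expand $\Lambda_t$ in powers of $g$ in the interaction picture of $L_0+H^\Sigma$. The free rotation is an isometry of $\R^3$. Odd orders vanish, and by Wick's theorem the term of order $2m$ has norm at most $(4cg^2t)^m/m!$, where
$$c=\sum_i\int_0^\infty|\langle F_i,(F_i)_v\rangle|\,dv<\infty .$$
Put $t=T/g^2$. As $g\to0$, the oscillating parts of the second order term average out, and this term converges to $T\mathcal D$. Modulo scalars,
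$$\mathcal D\sigma_3=-\lambda\sigma_3,\qquad\mathcal D\sigma_\pm=(-\lambda/2\pm i\lambda')\sigma_\pm,$$
where $\lambda'$ is real and
$$\lambda=2\pi\sum_i\sum_\pm\|f_{i,\beta_i}(\pm2\omega_0)\|_\cB^2=2\pi\sum_i\|\tilde f_i(2\omega_0)\|_\cB^2>0 .$$
Hence $\|\Lambda_{T/g^2}\|\le1-\lambda T/2+O(T^2)+o(1)$ as $g\to0$. Fix a small $T>0$. Then condition (b) of Lemma 2.2 holds with $r=0$ for all small $g\neq0$.

By (B1), the $F_i(s)$ form a compact subset of $L^1\cap L^2$ and $\lambda$ is continuous in $s$. The estimates are therefore uniform in $s$ if (FGR) holds throughout. $\Box$

\head{The deformed Liouvillean at arbitrary coupling}
Assume (AN). We construct a variant of the complex translated C-Liouvillean of [JP1, AS] that acts on Wick symbols. It is a continuum form of the hierarchy of [TK].

Let $\cK=M_2\otimes\cF(\h\oplus\h)^{\otimes n}$, with the Hilbert--Schmidt product on $M_2$. Denote its annihilation operators by $d_i(\xi)$, its number operators by $\hat N_i$ and $\hat N=\sum_i\hat N_i$, and its translation generator by $\hat L_0$. Let $\cK_1$ be the linear span of the vectors
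$$\psi=M\otimes\bigotimes_i(\xi_{i1}\wedge\dots\wedge\xi_{im_i}),\qquad e^{\mu|x|}\xi_{ij}\in\h\oplus\h .$$
Let $\cK_0\subset\cK_1$ be the dense subspace obtained with compactly supported $\xi_{ij}$. For $\xi=(h,k)$ put $B_i(\xi)=a_i^*(h)+a_i(\bar k)$, and define the linear map
$$w(\psi)=M\prod_i{:}B_i(\xi_{i1})\cdots B_i(\xi_{im_i}){:}\ \in\A .$$
By Wick's theorem, left and right multiplication of $w(\psi)$ by $\varphi_i(F)$ act on $\psi$ as
$$d_i^*(F,\bar F)+d_i(F,0)\quad\text{and}\quad\big(d_i^*(F,\bar F)-d_i(0,\bar F)\big)(-1)^{\hat N_i},$$
respectively.

Let $D$ be the second quantization of multiplication by $e^{\mu x}$, defined on $\cK_1$. It maps $\cK_0$ onto itself, and $De^{it\hat L_0}=e^{it\hat L_0-\mu t\hat N}D$. With $F^\pm=e^{\pm\mu x}F$, conjugation by $D$ turns the two multiplication operators into
\begin{align*}
\Phi_i^{\rm l}&=d_i^*(F_i^+,\bar F_i^+)+d_i(F_i^-,0),\\
\Phi_i^{\rm r}&=\big(d_i^*(F_i^+,\bar F_i^+)-d_i(0,\bar F_i^-)\big)(-1)^{\hat N_i}.
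\end{align*}
These are bounded by (AN). Let $\sigma_j^{\rm l}$ and $\sigma_j^{\rm r}$ denote left and right multiplication on $M_2$. For $\theta\in\{\pm1\}^n$ and $g\in\C$, put
$$G_\theta(g)=i\hat L_0-\mu\hat N+i\omega_0(\sigma_3^{\rm l}-\sigma_3^{\rm r})
+ig\sum_i\big(\sigma_1^{\rm l}\Phi_i^{\rm l}-\theta_i\sigma_1^{\rm r}\Phi_i^{\rm r}\big).$$
This is a bounded perturbation of the generator of a contraction semigroup, and $e^{tG_\theta(g)}$ is entire in $g$. We write $G_+$ when all $\theta_i=1$. The vector ${\bf e}=1\otimes\Omega$, with $\Omega$ the vacuum, satisfies $G_+(g){\bf e}=0$.

For each $\chi\in\cK_0$ there is a normal functional $\ell_\chi$ on $B(\cH)$ with
$$\ell_\chi(w(\psi))=\langle\chi,D\psi\rangle\qquad(\psi\in\cK_1).$$
Indeed, the graded commutators with $a_i(h)$ and $a_i^*(k)$ are normal maps that act on symbols as $d_i(h,0)$ and $d_i(0,\bar k)$, and the vacuum expectation extracts the zero-particle component. Conversely, by Wick's theorem every matrix element between product vectors with compactly supported wave functions is some $\ell_\chi$. So these functionals are dense among the normal ones.

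Let $L_\theta$ be $L$ with each $F_i$ replaced by $\theta_iF_i$. The Dyson series of the two sides below converge in norm and agree term by term, so for real $g$,
\begin{equation}\label{link}
\langle\chi,e^{tG_\theta(g)}D\psi\rangle=\ell_\chi\big(e^{itL}w(\psi)e^{-itL_\theta}\big)\qquad(\chi,\psi\in\cK_0).
\end{equation}
In particular, these matrix elements are bounded for $t\ge0$.

\head{Lemma A.1}
{\it For every real $g$, the operator $\cT=\bigoplus_\theta e^{G_\theta(g)}$ has spectral radius $1$ and essential spectral radius at most $e^{-\mu}$.}

\bigskip
\noindent{\it Proof.} Fix an integer $m\ge1$ and write $e^{mG_\theta}=e^{im\hat L_0}\Gamma_\theta$. The propagator $\Gamma_\theta$ involves a compact family of translated test functions. Projecting them onto a large finite-dimensional subspace $\kk\subset\h\oplus\h$ gives a propagator $\Gamma_\theta'$ that is arbitrarily close to $\Gamma_\theta$ in norm.

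Factor $\cK=\cK_\kk\otimes\cF(\kk^\perp)^{\otimes n}$, where $\cK_\kk$ is finite dimensional. The operator $\Gamma_\theta'$ conserves the numbers $q_i$ of particles in $\kk^\perp$. Let $M_\theta$ be its restriction to the sector $q=0$. On a general sector it acts as
$$e^{-\mu m\sum_iq_i}\,M_{\theta'}\otimes1,\qquad\theta_i'=(-1)^{q_i}\theta_i .$$
So $\Gamma_\theta'$ is the sum of a finite rank operator and an operator of norm at most $e^{-\mu m}\max_{\theta'}\|\Gamma_{\theta'}'\|$. Letting $\kk$ increase, we obtain
$$\|\cT^m\|_{\rm ess}\le e^{-\mu m}\|\cT^m\| .$$
The spectral radius formula now gives $r_{\rm ess}(\cT)\le e^{-\mu}r(\cT)$, and $r(\cT)\ge1$ because of the fixed vector ${\bf e}$.

By the analytic Fredholm theorem, every spectral point of modulus greater than $r_{\rm ess}(\cT)$ is a pole of the resolvent, with finite rank spectral projection. By (\ref{link}), the matrix elements of $(z-\cT)^{-1}$ between vectors of a dense set extend analytically to $|z|>1$. So there is no pole there, and $r(\cT)=1$. $\Box$

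\head{Proof of Theorem 4.2(iii)}
Let $\overline\cT(g)$ be the operator induced by $e^{G_+(g)}$ on $\cK/\C{\bf e}$. For real $g$, its spectral radius is at most $1$ and its essential spectral radius is at most $e^{-\mu}$. We claim that $W$ is relaxing if and only if $r(\overline\cT(g))<1$.

Suppose $r(\overline\cT)<1$. The operators $e^{vG_+}-1$, $0\le v\le1$, factor through the quotient. Hence $e^{tG_+}$ converges exponentially fast to an operator with range $\C{\bf e}$. Since $\langle\chi,{\bf e}\rangle=\ell_\chi(1)$, relaxation follows from (\ref{link}) and density.

Conversely, suppose that $W$ is relaxing. By (\ref{link}), $\langle\chi,\overline\cT^{\,m}\psi\rangle\to0$ for $\psi\in\cK_0$ and $\chi\in\cK_0\cap{\bf e}^\perp$. Therefore
$$(|z|-1)\langle\chi,(z-\overline\cT)^{-1}\psi\rangle\to0\qquad\text{as }|z|\downarrow1 .$$
By density this excludes poles on the unit circle, and the claim follows.

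Fix a real $g_0$, and choose a circle $|z|=\varrho\in(e^{-\mu},1)$ in the resolvent set of $\overline\cT(g_0)$. For $g$ near $g_0$, the spectrum outside this circle is that of a finite matrix $M(g)$ depending analytically on $g$ ([Ka], VII.1.3). For real $g$ near $g_0$, the function
$$q(g)=\det\big(1-M(g)\otimes\overline{M(g)}\big)=\prod_{j,l}\big(1-z_j(g)\overline{z_l(g)}\big)$$
is real analytic, where the $z_j(g)$ are the eigenvalues of $M(g)$ and an empty product equals $1$. Since $|z_j(g)|\le1$, it vanishes exactly when $g$ is exceptional.

Thus each real $g_0$ has a neighborhood in which either every coupling is exceptional, or none is apart from possibly $g_0$. The points of the first kind form an open and closed subset of $\R$. By Theorem 4.2(ii) this subset is not $\R$, so it is empty. $\Box$

\head{An exceptional coupling: proof of Proposition 4.4}
Conditions (FGR) and (AN) are evident. We use a Jordan--Wigner transformation, in the spirit of the solvable example in [AJPP].

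Label the physical fields by their glued test functions, and extend this labeling complex linearly to fields $\phi_i(k)$, $k\in L^2(\R,du)$. Write $\tilde f=\tilde f_1=\tilde f_2$. Then $\{\phi_i(\tilde f),\phi_i(k)\}=\langle\tilde f,k\rangle$, and the free dynamics multiplies $k$ by $e^{itu}$. Put
$$\gamma=\sigma_1P_1,\quad\gamma'=\sigma_2P_1,\quad\chi_1(k)=iP_1\phi_1(k),\quad\chi_2(k)=\sigma_3P_1\phi_2(k).$$
Operators from different ones of these four families anticommute, $\gamma^2=\gamma'^2=1$, and the $\chi_i$ have the same anticommutators as the $\phi_i$. The product of any two of these operators lies in $\cO$. Moreover,
$$W=-i\big(\gamma\gamma'+g\gamma\chi_1(\tilde f)+g\gamma'\chi_2(\tilde f)\big).$$
With $\delta=i[L,\cdot\,]$ we obtain
\begin{align*}
\delta\gamma&=-2\gamma'-2g\chi_1(\tilde f),&\delta\chi_1(k)&=\chi_1(iuk)+g\langle\tilde f,k\rangle\gamma,\\
\delta\gamma'&=2\gamma-2g\chi_2(\tilde f),&\delta\chi_2(k)&=\chi_2(iuk)+g\langle\tilde f,k\rangle\gamma' .
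\end{align*}
Take $k=-2ig(u+1)e^{-u^2}$. Then $iuk-2g\tilde f=ik$, and
$$g\langle\tilde f,k\rangle=\tfrac32ig^2\sqrt{\pi/2}=3i .$$
It follows that $\zeta=\gamma-i\gamma'+\chi_1(k)-i\chi_2(k)$ satisfies $\delta\zeta=i\zeta$.

The square $\zeta^2$ is a scalar and satisfies $\delta(\zeta^2)=2i\zeta^2$, so it vanishes. Since $\zeta\ne0$, the operator $\zeta^*\zeta\in\cO$ is not a scalar. It is a constant of motion, so normal states with different expectations of $\zeta^*\zeta$ cannot have the same limit. $\Box$

\end{document}
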